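\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gG}{\mathbf{G}}
\newcommand{\gH}{\mathbf{H}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
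\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rec}{rec}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\defterm}[1]{\textbf{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{Small heights and special points of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $S$ be a Shimura variety, $A$ a semiabelian variety over $\Qbar$ and $\Gamma \subset A(\Qbar)$ a subgroup of finite rank.
We prove that an irreducible subvariety of $S \times A$ is the product of a special subvariety and a coset if it has Zariski dense sets of points $(s,a)$ with $s$ special and $a$ arbitrarily close to $\Gamma$ in canonical height.
This settles the André--Oort--Mordell--Lang--Bogomolov conjecture, which Buium and Poonen had proved for modular curves.
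The main step is a lower bound for heights over abelian extensions of all number fields of a given degree, which also answers a question of Baker and Silverman.
\end{abstract}

\section{Introduction} \label{sec:intro}

The purpose of this paper is to prove a common generalisation of the André--Oort, Mordell--Lang and Bogomolov conjectures, for the product of a Shimura variety and a semiabelian variety.
It extends a theorem of Buium and Poonen (\cite{BP09} Theorem~2.3) on the product of a modular curve and an abelian variety.
The statement for an arbitrary Shimura variety and an abelian variety was proposed by Baldi as the André--Oort--Mordell--Lang--Bogomolov conjecture (see \cite{Bal20} section~5).

In the theorem below, $\CM$ denotes the set of special points of $S$, and a \defterm{coset} is a translate of a semiabelian subvariety.
We write $\norm{\cdot}$ for the seminorm on $A(\Qbar)$ defined by a canonical height (see section~\ref{ssec:definitions}).
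For a subgroup $\Gamma \subset A(\Qbar)$, we put
\[ \Gamma_\eps = \{ \gamma + b \mid \gamma \in \Gamma, \ b \in A(\Qbar), \ \norm{b} \leq \eps \}. \]

\begin{theorem} \label{main}
Let $S$ be a Shimura variety, $A$ a semiabelian variety over $\Qbar$ and $\Gamma \subset A(\Qbar)$ a subgroup of finite rank.
Let $X \subset S \times A$ be an irreducible closed subvariety.

Suppose that $X \cap (\CM \times \Gamma_\eps)$ is Zariski dense in $X$ for every $\eps > 0$.

Then $X = S' \times A'$, where $S'$ is a special subvariety of $S$ and $A'$ is a coset in~$A$.
\end{theorem}

For $A = 0$, this is the André--Oort conjecture, whose proof was completed by Pila, Shankar and Tsimerman (see \cite{PST21}).
When $S$ is a point, it is Poonen's conjecture ``Mordell--Lang plus Bogomolov.''
That was proved for abelian varieties by Poonen and by Zhang (see \cite{Poo99} and \cite{Zha00}) and in general by Rémond (see \cite{Rem03}).
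We use both of these theorems.

A good deal is known when $\Gamma_\eps$ is replaced by $\Gamma$.
Pila and Tsimerman described the linear relations between images of CM points in an elliptic curve (see \cite{PT22}).
Fu and Zhao extended this to correspondences which are finite over an arbitrary Shimura variety (see \cite{FZ24}), and Richard and Yafaev have obtained related results for the universal abelian variety (see \cite{RY26}).
Baldi showed that the statement without $\eps$ follows from the Zilber--Pink conjecture for mixed Shimura varieties.
That conjecture is the subject of the very recent preprint \cite{Ope26}, which we know only through citations and do not use.

The Zilber--Pink conjecture makes no assertion about non-torsion points of small height, and Pila and Tsimerman remark that their method does not recover this part of the theorem of Buium and Poonen.
Apart from modular curves, Buium and Poonen dealt with $\Gamma_\eps$ for graphs of morphisms from Shimura curves.
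To our knowledge, these were the only cases which had been treated with both factors non-trivial.
Theorem~\ref{main} imposes no condition on $S$, $A$ or $X$.
Baldi also proposed a variant with a Hecke orbit in place of $\CM$, and we do not prove that variant.

\subsection{The strategy for proving Theorem~\ref{main}}

We show that the fields of definition of special points, taken all together, carry only finitely many small points of $A$.

\begin{theorem} \label{special-gap}
Let $S$ be a Shimura variety and $A$ a semiabelian variety, both defined over a number field $k$.
For every positive integer $d$, there are a real number $\eps > 0$ and a positive integer $N$ such that:

For every special point $s \in S$ and every $x \in A(\Qbar)$, if $[k(s,x) : k(s)] \leq d$ and $\norm{x} \leq \eps$, then $Nx = 0$.
\end{theorem}

Theorem~\ref{main} is deduced as follows.
We may assume that the stabiliser of $X$ in $A$ is finite.
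Take a sufficiently general point $(s,a) \in X \cap (\CM \times \Gamma_\eps)$.
As in \cite{Poo99} and \cite{Zha00}, the differences $\sigma a - a$ are small for all $\sigma \in \Gal(\Qbar/k)$, once $k$ is large enough.

We use these differences twice.
First we take $\sigma$ fixing $s$.
A uniform version of the Bogomolov conjecture, applied to the fibre of $X$ over $s$, then bounds the degree of $a$ over $k(s)$.
Next we let $\sigma$ be arbitrary, and apply Theorem~\ref{special-gap} to the special point $(s, \sigma s)$ of $S \times S$.
This bounds the degree of $a$ over $k$ itself.
Thus a positive proportion of the Galois orbit of $s$ lies in the fibre of $X$ over $a$.
The André--Oort conjecture for a power of $S$ shows that this can happen only if $X$ is a product.

\subsection{Special points and canonical heights} \label{ssec:definitions}

We identify a variety over $\Qbar$ with its set of $\Qbar$-points, and write $G_K = \Gal(\Qbar/K)$ for a number field $K$.

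A \defterm{Shimura variety} $S$ is a geometrically connected component of the canonical model of $\Sh_\cK(\gG, \cD)$, for a Shimura datum $(\gG, \cD)$ and a compact open subgroup $\cK \subset \gG(\bA_f)$ (see \cite{Mil05}).
We say that $S$ is defined over $k$ if $k$ contains the reflex field and $S$ is stable under $G_k$.
A point of $S$ is \defterm{special} if its Mumford--Tate group is a torus.
The set of special points is stable under $G_k$ (see \cite{Mil83}).

Let $A$ be an extension of an abelian variety $A_0$ by $\Gm^\rho$.
The inclusion $\Gm^\rho \subset (\bP^1)^\rho$ gives a projective compactification $\bar{A}$ of $A$, with boundary divisor $\partial$.
Let $h_\partial$ be a logarithmic Weil height for $\partial$, and put
\[ \hat{h}_{\mathrm{lin}}(x) = \lim_{n \to \infty} h_\partial(nx)/n. \]
Let $\hat{h}_{\mathrm{quad}}(x)$ be the Néron--Tate height of the image of $x$ in $A_0$, for a symmetric ample line bundle.
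The canonical height on $A$ is $\hat{h}_{\mathrm{lin}} + \hat{h}_{\mathrm{quad}}$.
We work instead with
\[ \norm{x} = \hat{h}_{\mathrm{lin}}(x) + \hat{h}_{\mathrm{quad}}(x)^{1/2}, \]
which affects only the values of $\eps$ in our statements.
When we say that $A$ is defined over $k$, we mean that the extension and the line bundle are defined over~$k$.

We will use the following standard properties (see \cite{Rem03} or \cite{Kuh20} section~3).
\begin{enumerate}[(i)]
\item $\norm{x+y} \leq \norm{x} + \norm{y}$ and $\norm{nx} = \abs{n} \, \norm{x}$ for $n \in \bZ$.
\item $\norm{\sigma x} = \norm{x}$ for $\sigma \in G_k$, and $\norm{x} = 0$ if and only if $x$ is torsion.
\item A subset of $A$ is bounded for $\norm{\cdot}$ if and only if it has bounded Weil height in a projective embedding of $\bar{A}$.
\end{enumerate}
By (iii), a homomorphism $f$ of semiabelian varieties takes bounded sets to bounded sets.
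Since $A(\Qbar)$ is divisible, (i) then shows that $\norm{f(x)}$ is at most a constant multiple of $\norm{x}$.

\subsection{The height bound over abelian extensions and further remarks}

Each special point is defined over an abelian extension of a number field of bounded degree, but this number field varies with the point.
To prove Theorem~\ref{special-gap}, we therefore need a height bound which is uniform in the base field.

\begin{theorem} \label{abelian-gap}
Let $A$ be a semiabelian variety defined over a number field $k$.
For every positive integer $d$, there is a real number $\eps > 0$ such that:

For every number field $K \supset k$ with $[K:\bQ] \leq d$ and every non-torsion point $x \in A(\Qbar)$ with $[\Kab(x) : \Kab] \leq d$, we have $\norm{x} > \eps$.
\end{theorem}

For $A = \Gm$, bounds of this kind begin with Amoroso and Dvornicich (see \cite{AD00}).
Amoroso and Zannier treated points of bounded degree over $\Kab$ for a fixed field $K$ (see \cite{AZ00}), and points over $\Kab$ uniformly in $K$ (see \cite{AZ10}).
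Baker and Silverman treated $A(\Kab)$ for an abelian variety $A$ and a fixed field $K$ (see \cite{BS04}).
They asked whether their theorem extends to semiabelian varieties, and Theorem~\ref{abelian-gap} shows that it does.
For recent work in this direction, see \cite{Jen25} on uniform bounds for CM elliptic curves and \cite{FP26} on rational maps of $\bP^1$.

Theorem~\ref{special-gap} has the following consequences, which do not involve $\Gamma$.

\begin{corollary} \label{discrete}
Let $S$ be a Shimura variety and $A$ a semiabelian variety over $\Qbar$.
\begin{enumerate}[(i)]
\item Let $Y \subset S \times A$ be a subvariety with finite fibres over $S$.
There are $\eps > 0$ and $N \geq 1$ such that any two points $(s,a)$, $(s',a')$ of $Y \cap (\CM \times A)$ satisfy either $N(a - a') = 0$ or $\norm{a - a'} > \eps$.
\item Let $f$ be a rational function on $S$ over $\Qbar$.
There is $\eps > 0$ such that only finitely many algebraic numbers of logarithmic height at most $\eps$ are values of $f$ at special points.
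\end{enumerate}
\end{corollary}

Indeed, (i) is Theorem~\ref{special-gap} for the special point $(s,s') \in S \times S$ and $x = a - a'$, while (ii) is Theorem~\ref{special-gap} for $A = \Gm$.

\subsection{Comparison with Theorem~2.3 of \cite{BP09}}

Buium and Poonen compare two limit measures.
Galois orbits of CM points equidistribute for the hyperbolic measure on the modular curve, while Galois orbits of points close to $\Gamma$ equidistribute for a Haar measure.
These measures turn out to be incompatible with the existence of a correspondence between the two factors.

There are two obstacles to doing this in higher dimension.
Equidistribution of Galois orbits of special points is a much stronger statement than the André--Oort conjecture.
Moreover, both projections of $X$ may have fibres of positive dimension, and then it is not clear why the two measures should be incompatible.
In this situation, the height of $a$ also gives no control over the height of $s$.

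We work at two fixed primes instead.
The only information about Shimura varieties in the proof of Theorem~\ref{special-gap} comes from the reciprocity law.
Class field theory was used to study Heegner points in a related way by Nekovář and Schappacher (see \cite{NS99}) and by Kühne (see \cite{Kuh21}).

\subsection{Outline of paper}

Section~\ref{sec:abelian} contains the proof of Theorem~\ref{abelian-gap}.
In section~\ref{sec:torsion} we bound the torsion of $A$ over the fields of definition of special points, and deduce Theorem~\ref{special-gap}.
In section~\ref{sec:families} we prove versions in families of the Bogomolov and André--Oort conjectures, and combine them with Theorem~\ref{special-gap} to obtain Theorem~\ref{main}.

\section{Height bound over abelian extensions} \label{sec:abelian}

In this section we prove Theorem~\ref{abelian-gap}.
We follow the division into cases which was introduced in \cite{AD00} and used in \cite{AZ00} and \cite{BS04}.
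If a fixed prime $p$ has bounded ramification, then a polynomial in Frobenius moves $x$ close to the origin $p$-adically.
If $p$ is highly ramified, then $gx - x$ is close to the origin for a suitable element $g$ of the Galois group.
Either way, the new point is small and is close to the origin at many places, so it is torsion.

In the first case this is a contradiction.
In the second case it is not, because $x$ may have conjugates which differ from it by torsion points.
To deal with this, we apply to $x$ an element $\theta$ of the group ring of $G_K$ which kills all torsion points.
Similar devices appear for $\Gm$ in \cite{AZ10} and \cite{Hab13}.
Since the Galois action on $x$ is not abelian, we must take care that $\theta$ does not lose information.
We ensure this by making $\theta$ close to a non-zero scalar as an operator on $A(\Qbar) \otimes \bQ$.

\subsection{Notation} \label{ssec:notation}

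Throughout this section, $K$ is a number field which contains $k$ and has degree at most $d$ over $\bQ$, and $\mu$ is the Haar probability measure on $G_K$.
Constants may depend on $A$, $k$, $\norm{\cdot}$ and $d$, but not on $K$ or on any point of $A$.

Let $V = A(\Qbar) \otimes \bQ$, and write $\bar{x}$ for the image in $V$ of a point $x$.
Then $\norm{\cdot}$ is a norm on the $\bQ$-vector space $V$, and $G_k$ acts by isometries.

\subsubsection{Integral models}

After inverting a positive integer in $\cO_k$, we can extend $A$ to an extension $\cA$ of an abelian scheme by $\Gm^\rho$.
We can also arrange that a projective embedding of $\bar{A}$ extends to the associated $(\bP^1)^\rho$-bundle.
Let $h$ be the logarithmic Weil height for this embedding.

Put $\nu = 2 \dim A_0 + 1$.
Choose two distinct primes $p$ and $p'$ which do not divide the inverted integer and which satisfy
\begin{equation} \label{eqn:large-primes}
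(1 + \ell^{-1/2})^{2\nu} \leq 4/3 \quad \text{for } \ell = p, p'.
\end{equation}

Fix an embedding $\Qbar \subset \Qbar_p$, with $\abs{p} = 1/p$.
Let $\cO$ be the valuation ring of $\Qbar_p$.
For $0 < r < 1$, put
\[ I_r = \{ z \in \cO \mid \abs{z} \leq r \}, \qquad U(r) = \ker \bigl( \cA(\cO) \to \cA(\cO/I_r) \bigr). \]

Let $F \subset \Qbar_p$ be a finite extension of $\bQ_p$ which contains $k$.
Abelian schemes are proper and $\Gm$-torsors over $\cO_F$ are trivial, so every $x \in A(F)$ can be written as
\begin{equation} \label{eqn:decomposition}
x = x_0 + (u_1, \dotsc, u_\rho) \quad \text{with } x_0 \in \cA(\cO_F), \ u_i \in F^\times.
\end{equation}
The number
\[ \lambda(x) = \sum_i \bigl\lvert \log \abs{u_i} \bigr\rvert \]
depends only on $x$.
It vanishes if and only if $x \in \cA(\cO)$, and $\lambda(nx) = \abs{n} \lambda(x)$.
By trivialising the torsor locally, we see that $\lambda$ is the local height for $\partial$ defined by our integral model.

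\subsubsection{Frobenius elements}

Let $w$ be a place of $\Qbar$ above $\ell \in \{ p, p' \}$, and let $q > 1$ be a power of $\ell$.
A \defterm{$q$-Frobenius} at $w$ is an element $\phi \in G_k$ which fixes $w$ and induces $z \mapsto z^q$ on its residue field.
Given such an element, the reduction of $\cA$ at $w$ is defined over $\bF_q$.
Let $\chi$ be the characteristic polynomial of the Frobenius endomorphism of its abelian part over $\bF_q$, and put
\[ P_\phi(T) = (T - q) \chi(T) \in \bZ[T]. \]
This polynomial is monic of degree $\nu$.
By Weil's theorem, its roots have absolute value $q$ or $q^{1/2}$.

We call an element $\theta \in \bZ[G_k]$ \defterm{dominant} if $\theta = c + \sum_i c_i \gamma_i$, where $\gamma_i \in G_k$, $c$~is a non-zero integer and $\sum_i \abs{c_i} \leq \abs{c}/3$.
Then
\begin{equation} \label{eqn:dominant}
\norm{c^{-1} \theta v - v} \leq \tfrac{1}{3} \norm{v} \quad \text{for all } v \in V.
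\end{equation}
In particular, a dominant element acts injectively on $V$.

\begin{lemma} \label{frobenius}
Let $\phi$ be a $q$-Frobenius at a place $w$ above $\ell \in \{ p, p' \}$.
\begin{enumerate}[(i)]
\item If $x \in A(\Qbar)$ is $w$-integral on $\cA$, then $P_\phi(\phi) x$ reduces to $0$ at $w$.
\item $P_\phi(\phi)$ kills every torsion point of order prime to $\ell$.
\item The sum of the absolute values of the coefficients of $P_\phi$ is at most $(1+q)^\nu$, and also at most $(4/3)^{1/2} \abs{P_\phi(0)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under reduction, $\phi$ becomes the Frobenius endomorphism.
Its image under $\chi$ maps the special fibre into the split torus, on which Frobenius is multiplication by $q$.
This proves (i).
Part (ii) follows because $\cA[n]$ is finite étale at $w$ when $\ell \nmid n$.
The sum in (iii) is at most
\[ \prod_\omega (1 + \abs{\omega}) = \abs{P_\phi(0)} \prod_\omega (1 + \abs{\omega}^{-1}), \]
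where $\omega$ runs over the roots of $P_\phi$.
We conclude by \eqref{eqn:large-primes}.
\end{proof}

\subsection{Small points which are close to the origin}

Part (ii) of the next lemma is Liouville's inequality, strengthened by multiplying by a power of $p$ as in \cite{Hab13} and \cite{ADZ14}.

\begin{lemma} \label{liouville}
\begin{enumerate}[(i)]
\item Every $x \in A(\Qbar)$ satisfies $\int_{G_K} \lambda(\tau x) \, d\mu(\tau) \leq d \, \norm{x}$.
\item For all $\eta > 0$ and $0 < r < 1$, there is $\eps > 0$, independent of $K$, such that:

If $\norm{x} \leq \eps$ and $\mu \{ \tau \in G_K \mid \tau x \in U(r) \} \geq \eta$, then $x$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
The contribution of the places above $p$ to an absolute height is an average over $G_\bQ$, and $G_K$ has index at most $d$ in $G_\bQ$.
Since $\partial$ is effective, its local heights on $A$ may all be chosen non-negative.
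Hence
\[ \frac{1}{d} \int_{G_K} \lambda(\tau x) \, d\mu(\tau) \leq h_\partial(x) + O(1). \]
Replace $x$ by $nx$, divide by $n$ and let $n \to \infty$ to get (i).

The formal group law of $\cA$ shows that $p \, U(r) \subset U(\max(r/p, r^2))$.
Thus for each $r' \in (0,1)$ there is an integer $n = n(r, r')$ such that $p^n U(r) \subset U(r')$.
Take $\eps = p^{-n}$, and suppose that $x$ is a non-torsion point satisfying the conditions of (ii).
Then $y = p^n x$ is non-zero and $\norm{y} \leq 1$, so $h(y)$ is at most a constant $C_1$ independent of $r'$.

Let $(y_i)$ and $(o_i)$ be projective coordinates of $y$ and of the origin.
Choose $i, j$ such that $y_i o_j - y_j o_i \neq 0$.
At a place where $y$ lies in $U(r')$, this number has absolute value at most $r' \max_l \abs{y_l} \max_l \abs{o_l}$.
The product formula therefore gives
\[ (\eta/d) \log(1/r') \leq C_1 + h(0) + \log 2. \]
This is false if $r'$ was chosen small enough.
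\end{proof}

\subsection{Highly ramified abelian extensions}

The first paragraph of the following proof gives a version of the congruence used in \cite{AZ00} and \cite{AZ10}.
We need it to persist in extensions of bounded degree.

\begin{lemma} \label{ramification}
For every positive integer $D$, there are constants $C_2$ and $r \in (0,1)$, depending on $p$, $d$ and $D$, such that:

Let $K_v \subset L_v$ be the completions in $\Qbar_p$ of $K$ and of a finite abelian extension $L/K$.
If the ramification index $e$ of $L_v/K_v$ exceeds $C_2$, then there is $\sigma \in \Gal(L_v/K_v)$ of order $p$ with the following property.
For every extension $F/L_v$ of degree at most $D$, we can extend $\sigma$ to $g \in \Gal(\Qbar_p/K_v)$ so that
\[ gy - y \in U(r) \quad \text{for all } y \in A(F). \]
\end{lemma}

\begin{proof}
Let $q \leq p^d$ be the size of the residue field of $K_v$, and let $\Delta = \Gal(L_v/K_v)$.
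The jumps in the upper ramification filtration of $\Delta$ are integers, and for each integer $u \geq 0$ the group $\Delta^u$ is the image of the $u$-th unit group of $K_v$ (\cite{Ser79} Chapter~XV, \S2).
In particular $[\Delta^0 : \Delta^1] < q$.
Take $C_2 \geq p^d$.
Then there is a largest integer $u \geq 1$ such that $\Delta^u \neq 1$, and $\Delta^u$ is a quotient of the additive group of $\bF_q$.
Choose any $\sigma \neq 1$ in $\Delta^u$; it has order $p$.
In the lower numbering, $\Delta^u = \Delta_n$ where
\[ n = \int_0^u [\Delta^0 : \Delta^t] \, dt \geq [\Delta^0 : \Delta^u] \geq e/q. \]
A uniformiser of $L_v$ has absolute value at most $p^{-1/(de)}$.
So, with $r_0 = p^{-1/(dp^d)}$, we have $\abs{\sigma z - z} \leq r_0$ for all $z \in \cO_{L_v}$.

Write $\cO_F = \cO_{L_v}[\alpha]$ (\cite{Ser79} Chapter~III, \S6), and let $f$ be the minimal polynomial of $\alpha$ over $L_v$.
Then $\abs{f^\sigma(\alpha)} = \abs{f^\sigma(\alpha) - f(\alpha)} \leq r_0$.
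Hence $f^\sigma$ has a root $\alpha'$ such that $\abs{\alpha' - \alpha} \leq r_0^{1/D}$.
Choose $g$ extending $\sigma$ with $g\alpha = \alpha'$, and put $r = r_0^{1/(2D)}$.
We get
\begin{equation} \label{eqn:congruence}
\abs{gz - z} \leq r^2 \quad \text{for all } z \in \cO_F.
\end{equation}

A uniformiser of $F$ has absolute value at least $p^{-1/e}$, which is at least $r$ if $C_2$ is large enough.
So \eqref{eqn:congruence} shows that $gz/z$ lies in the group $1 + I_r$ whenever $z$ is a unit or a uniformiser of $F$, and hence for every $z \in F^\times$.

Now write $y = y_0 + (u_1, \dotsc, u_\rho)$ as in \eqref{eqn:decomposition}.
By \eqref{eqn:congruence}, $gy_0 - y_0 \in U(r)$.
We have just shown that the point $(gu_i/u_i)_i$ of the torus is also in $U(r)$.
\end{proof}

\subsection{Removing torsion from the Galois action}

Choose a $q$-Frobenius $\phi \in G_K$ at our fixed place above $p$, and a $q'$-Frobenius $\phi' \in G_K$ at a place above $p'$, with $q \leq p^d$ and $q' \leq (p')^d$.
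Put
\[ \theta = P_\phi(\phi) \, P_{\phi'}(\phi'), \qquad \Phi = \{ \phi^i (\phi')^j \mid 0 \leq i, j \leq \nu \}. \]
Thus $\theta$ is a $\bZ$-linear combination of elements of $\Phi$.
By Lemma~\ref{frobenius}(ii), $\theta$ kills both the $p$-primary torsion and the prime-to-$p$ torsion of $A$.
By Lemma~\ref{frobenius}(iii), $\theta$ is dominant and $\norm{\theta x} \leq C_3 \norm{x}$ for all $x$, where $C_3 = (1+p^d)^\nu (1+(p')^d)^\nu$.

Let $H = \Gal(\Qbar/\Kab)$.
We call $x \in A(\Qbar)$ \defterm{reduced} if every element of $H$ which fixes $\bar{x}$ also fixes $x$.
Since $H$ is normal in $G_K$, the $G_K$-conjugates of a reduced point are reduced.

\begin{lemma} \label{descent}
Let $x$ be reduced.
If $g \in G_K$ fixes $\gamma \bar{x}$ for every $\gamma \in \Phi$, then $g$ fixes $\theta x$.
\end{lemma}

\begin{proof}
Let $\gamma \in \Phi$.
Both $g$ and $\gamma^{-1} g \gamma$ fix $\bar{x}$, because $1$ and $\gamma$ are in $\Phi$.
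So the commutator $g^{-1} \gamma^{-1} g \gamma \in H$ fixes $\bar{x}$, and therefore fixes $x$.
This says that $g \gamma x = \gamma g x$.
It follows that
\[ g \theta x = \theta g x = \theta x + \theta(gx - x). \]
The last term vanishes because $gx - x$ is torsion.
\end{proof}

\subsection{Proof of Theorem~\ref{abelian-gap}}

Let $x$ be a non-torsion point whose $H$-orbit has at most $d$ elements.
We will obtain a contradiction if $\norm{x}$ is less than a suitable positive constant.

Replace $x$ by the sum of its distinct conjugates under the stabiliser of $\bar{x}$ in $H$.
This multiplies $\bar{x}$ by an integer between $1$ and $d$, and allows us to assume that $x$ is reduced.

The stabiliser in $G_K$ of the set $H\bar{x}$ is open and contains $H$.
It is therefore $G_L$ for some finite abelian extension $L/K$.
For each $\gamma \in G_K$, the $G_L$-orbit of $\gamma \bar{x}$ is $\gamma H \bar{x}$, which has at most $d$ elements.
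Lemma~\ref{descent} now gives
\begin{equation} \label{eqn:degree}
[L(\theta x') : L] \leq C_4 := d^{(\nu+1)^2} \quad \text{for every } G_K\text{-conjugate } x' \text{ of } x.
\end{equation}
Let $C_2$ and $r$ be given by Lemma~\ref{ramification} for $D = C_4^{pd}$.
Let $e$ be the ramification index of $L/K$ at our fixed place above $p$.

\subsubsection{The case $e \leq C_2$}

Put $y = \theta x$.
This point is not torsion, because $\theta$ is dominant.
For $\tau \in G_K$, put
\[ z_\tau = P_\phi(\tau^{-1} \phi \tau) \, y, \quad \text{so that} \quad \tau z_\tau = P_\phi(\phi) \, \tau y. \]
The element $P_\phi(\tau^{-1} \phi \tau)$ is also dominant, so $z_\tau$ is not torsion.
Furthermore $\norm{z_\tau} \leq C_3^2 \norm{x}$.

Since $L/K$ is abelian, $\tau^{-1} \phi^i \tau \in \phi^i G_L$.
So by \eqref{eqn:degree}, the point $\tau^{-1} \phi^i \tau y$ takes at most $C_4$ values as $\tau$ varies.
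Hence $z_\tau$ takes at most $C_5 := C_4^{\nu+1}$ values.

Each $G_K$-conjugate of $y$ has degree at most $C_4$ over $L$.
Thus $\tau y$ and $\tau z_\tau$ are defined over an extension of $L$ of degree at most $C_5$.
The completion of this extension has ramification index at most $C_6 := d C_2 C_5$ over $\bQ_p$.
In particular, $\lambda(\tau y)$ is either $0$ or at least $(\log p)/C_6$.

If $\norm{x}$ is small enough, Lemma~\ref{liouville}(i) now shows that $\lambda(\tau y) = 0$ for a set of $\tau$ of measure at least $1/2$.
For these $\tau$, the point $\tau z_\tau$ reduces to $0$ by Lemma~\ref{frobenius}(i), and so lies in $U(p^{-1/C_6})$.
Consequently one of the values $z$ of $z_\tau$ satisfies
\[ \mu \{ \tau \in G_K \mid \tau z \in U(p^{-1/C_6}) \} \geq 1/(2C_5). \]
If $\norm{x}$ is small enough, then $z$ is torsion by Lemma~\ref{liouville}(ii).
This is a contradiction.

\subsubsection{The case $e > C_2$}

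Let $\sigma \in \Gal(L/K)$ be the element of order $p$ given by Lemma~\ref{ramification}, and let $G' \subset G_K$ be the preimage of the group generated by $\sigma$.
The orbit $G' \bar{x}$ has $m \leq pd$ elements.
Write them as $\bar{x}_1, \dotsc, \bar{x}_m$, where the $x_j$ are conjugates of $x$.
Let $W \subset V$ be their span, and put
\[ y_j = \theta x_j, \qquad F = L(y_1, \dotsc, y_m). \]
By \eqref{eqn:degree}, $[F:L] \leq D$.

For each $\tau \in G_K$, apply Lemma~\ref{ramification} to the completion of $\tau F$.
We obtain $g' \in G_K$, extending $\sigma$, such that $g' \tau y_j - \tau y_j \in U(r)$ for all $j$.
The element $g_\tau = \tau^{-1} g' \tau$ also extends $\sigma$, because $L/K$ is abelian, and
\[ \tau(g_\tau y_j - y_j) \in U(r) \quad \text{for all } j. \]
There are at most $D$ possibilities for the restriction of $g_\tau$ to $F$.
So there is a single $g \in G_K$ extending $\sigma$ such that
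\[ \mu \{ \tau \in G_K \mid \tau(g y_j - y_j) \in U(r) \text{ for all } j \} \geq 1/D. \]
We have $\norm{g y_j - y_j} \leq 2 C_3 \norm{x}$.
If $\norm{x}$ is small enough, Lemma~\ref{liouville}(ii) shows that every $g y_j - y_j$ is torsion.
In other words, $g$ fixes every vector in $\theta W$.

Since $g \notin G_L$, it does not stabilise $H\bar{x}$, and so it does not fix $\bar{x}$.
Hence $w = g\bar{x} - \bar{x}$ is a non-zero vector in $W$.
Choose $n \geq 1$ such that $g^n \bar{x} = \bar{x}$, so that $\sum_{i=0}^{n-1} g^i w = 0$.
Let $w' = c^{-1} \theta w$, with $c$ as in \eqref{eqn:dominant}.
Because $g$ fixes $w'$,
\[ \norm{w'} = \frac{1}{n} \Bigl\lVert \sum_{i=0}^{n-1} g^i (w' - w) \Bigr\rVert \leq \tfrac{1}{3} \norm{w}. \]
But \eqref{eqn:dominant} also gives $\norm{w'} \geq \tfrac{2}{3} \norm{w}$.
This contradiction completes the proof of Theorem~\ref{abelian-gap}. \qed

\section{Torsion points and ring class extensions} \label{sec:torsion}

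Theorem~\ref{abelian-gap} does not bound the orders of torsion points, and indeed $A(\Kab)$ may have infinite torsion.
In this section we show that this does not occur for the abelian extensions which come from special points, and deduce Theorem~\ref{special-gap}.

We call a finite abelian extension of number fields $L/K$ a \defterm{ring class extension} if the Artin map $\bA_K^\times \to \Gal(L/K)$ is trivial on the group $\bA_f^\times$ of finite idèles of~$\bQ$.
The classical ring class fields of an imaginary quadratic field are examples.

\subsection{Fields of definition of special points}

\begin{lemma} \label{reciprocity}
Let $S$ be a Shimura variety defined over $k$.
There is a constant $C_7$ such that:

For every special point $s \in S$, there are a number field $K \supset k$ and a ring class extension $L/K$ satisfying $[K:\bQ] \leq C_7$ and $[L(s):L] \leq C_7$.
\end{lemma}

\begin{proof}
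There is a finite morphism over $k$ from $S$ to a Shimura variety for the adjoint datum.
Its fibres have bounded size, so we may assume that $\gG$ is adjoint.

Write $s = [x, g]$ with $x \in \cD$ and $g \in \gG(\bA_f)$.
Let $\gM$ be the Mumford--Tate torus of $x$, and let $K$ be the compositum of $k$ and the splitting field of $\gM$.
The Galois group of the splitting field is a finite subgroup of $\mathrm{GL}_n(\bZ)$ with $n \leq \dim \gG$.
By Minkowski's theorem, $[K:\bQ]$ is bounded.

Let $\rec \colon \Res_{K/\bQ} \Gm \to \gM$ be the reciprocity morphism of $x$, which is defined over $\bQ$.
By the definition of the canonical model (\cite{Mil05} section~12), $L = K(s)$ is abelian over $K$.
With a suitable normalisation, the Artin symbol of a finite idèle $u$ sends $s$ to $[x, \rec(u) g]$.

The group $\gM(\bR)$ is compact, because $\gG$ is adjoint and the Cartan involution defined by $x$ acts trivially on $\gM$.
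Hence $\rec$ is trivial on the split subtorus $\Gm \subset \Res_{K/\bQ} \Gm$.
It follows that $\bA_f^\times$ fixes $s$, so $L/K$ is a ring class extension.
\end{proof}

\subsection{Bounding torsion}

In a ring class extension, a certain product of Frobenius elements is trivial.
On the other hand, all the eigenvalues of Frobenius on $A$ have absolute value greater than~$1$.
The next proposition plays these two facts against each other.

\begin{proposition} \label{torsion}
Let $A$ be a semiabelian variety defined over $k$.
For every positive integer $d$, there is a positive integer $N$ such that:

For every number field $K \supset k$ with $[K:\bQ] \leq d$, every ring class extension $L/K$ and every torsion point $x \in A(\Qbar)$ with $[L(x):L] \leq d$, we have $Nx = 0$.
\end{proposition}

\begin{proof}
The primary components of $x$ are multiples of $x$.
So it suffices to find a constant $C_8$ which bounds the order of $x$ whenever this order is a prime power; we can then take $N = C_8!$.
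Assume that the order of $x$ is a prime power, and let $\ell$ be one of the primes $p$, $p'$ from section~\ref{ssec:notation} which does not divide it.

Let $v_1, \dotsc, v_n$ be the places of $K$ above $\ell$.
Normalise the local Artin maps so that uniformisers correspond to arithmetic Frobenius elements.
For each $i$, lift the local Artin symbol of $\ell \in K_{v_i}^\times$ to an element $\phi_i$ of a decomposition group in $G_K$ above $v_i$.
Then $\phi_i$ is a $q_i$-Frobenius, where $q_i = \ell^{[K_{v_i} : \bQ_\ell]} \leq \ell^d$.
The product of these symbols is the symbol of a finite idèle of $\bQ$, so
\begin{equation} \label{eqn:product}
\phi_1 \dotsm \phi_n \in G_L.
\end{equation}

Let $J$ be the group generated by the $G_K$-conjugates of $x$.
It is a subgroup of $A$ of prime power order, so it needs at most $2 \dim A$ generators.
By Nakayama's lemma, these generators may be chosen among the conjugates of $x$.
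Each conjugate has degree at most $d$ over $L$.
Hence the image $\Delta$ of $G_L$ in $\Aut(J)$ has order at most $d^{2 \dim A}$.
Put $b = (d^{2 \dim A})!$.

In the image of $G_K$ in $\Aut(J)$, the subgroup $\Delta$ is normal and contains all commutators.
The $b$-th power of any element centralises $\Delta$.
If $\alpha$ and $\beta$ centralise $\Delta$, then $[\alpha^b, \beta] = [\alpha, \beta]^b = 1$.
Therefore the elements $\phi_i^{b^2}$ commute on $J$.
By \eqref{eqn:product}, their product acts as an element of $\Delta$.
So the elements $\psi_i = \phi_i^{b^3}$ commute on $J$, and their product acts trivially.

Let $Q_i \in \bZ[T]$ be the monic polynomial whose roots are the $b^3$-th powers of the roots of $P_{\phi_i}$, with multiplicity.
Since $P_{\phi_i}(T)$ divides $Q_i(T^{b^3})$, Lemma~\ref{frobenius}(ii) shows that $Q_i(\psi_i)$ kills $J$.
Thus $J$ is a module over the finite free $\bZ$-algebra
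\[ R = \bZ[T_1, \dotsc, T_n] / (Q_1(T_1), \dotsc, Q_n(T_n)), \]
and it is killed by $\xi = T_1 \dotsm T_n - 1$.
By the Cayley--Hamilton theorem, the ideal $\xi R$ contains the integer
\[ \mathrm{Nm}_{R/\bZ}(\xi) = \prod (\omega_1 \dotsm \omega_n - 1), \]
where each $\omega_i$ runs over the roots of $Q_i$.
We have $1 < \abs{\omega_i} \leq \ell^{d b^3}$, $n \leq d$ and $\deg Q_i = \nu$.
So this integer is non-zero, its absolute value is at most a constant $C_8$ depending only on $A$, $k$ and $d$, and it kills $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{special-gap}]
Choose $K$ and $L$ as in Lemma~\ref{reciprocity}.
The degrees $[K:\bQ]$, $[L(x):L]$ and $[\Kab(x):\Kab]$ are all at most $d C_7$.
By Theorem~\ref{abelian-gap}, $x$ is torsion if $\eps$ is small enough.
Proposition~\ref{torsion} then supplies $N$.
\end{proof}

\section{Small points and special points in families} \label{sec:families}

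In this section we deduce Theorem~\ref{main} from Theorem~\ref{special-gap}.
We need to control small points in the fibres of $X \to S$ and special points in the fibres of $X \to A$.
In both cases we apply a known theorem to a high fibre power of the family.
This way of obtaining uniformity goes back to Bombieri and Zannier for tori (see \cite{BZ95}); a general form is Scanlon's automatic uniformity (see \cite{Sca04}).

We shall use the following three results.

\begin{theorem}[Rémond \cite{Rem03}] \label{remond}
Let $A$ be a semiabelian variety over $\Qbar$, $\Gamma \subset A(\Qbar)$ a subgroup of finite rank and $Z \subset A$ an irreducible closed subvariety.
If $Z \cap \Gamma_\eps$ is Zariski dense in $Z$ for every $\eps > 0$, then $Z$ is a coset.
\end{theorem}

The case $\Gamma = 0$ is due to David and Philippon (see \cite{DP00}).
For any closed subset $Z \subset A$, the Zariski closures of $Z \cap \Gamma_\eps$ stabilise as $\eps \to 0$.
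Applying the theorem to the components of the limit, we see that for small $\eps$ the set $Z \cap \Gamma_\eps$ lies in finitely many cosets contained in $Z$.

\begin{theorem}[Pila, Shankar and Tsimerman \cite{PST21}] \label{andre-oort}
The Zariski closure of a set of special points in a Shimura variety is a finite union of special subvarieties.
\end{theorem}

\begin{theorem} \label{bounded-degree}
A Shimura variety attached to an adjoint group, and defined over $k$, has only finitely many special points of any given degree over $k$.
\end{theorem}

Theorem~\ref{bounded-degree} is a combination of two bounds.
For a special point $s$ with Mumford--Tate torus $\gM$, let $\disc(s)$ be the absolute value of the discriminant of the splitting field of $\gM$, multiplied by the index of $\cK \cap \gM(\bA_f)$ in the maximal compact subgroup of $\gM(\bA_f)$.
By \cite{BSY23} Theorem~1, whose hypothesis is proved in \cite{PST21}, $\disc(s)$ is polynomially bounded in terms of $[k(s):k]$.
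By a theorem of Daw and Orr (\cite{DO16} Theorem~1.4 and section~1.2), a preimage of $s$ in a fixed fundamental set has algebraic coordinates of bounded degree, and height polynomially bounded in terms of $\disc(s)$.
Northcott's theorem finishes the argument.

\subsection{Small points in a family of subvarieties}

Uniform statements of the following kind are known, in stronger forms (see \cite{HLY26} and its references).
We give a short proof of the form which we need.

\begin{proposition} \label{uniform-bogomolov}
Let $T$ be a variety and $Y \subset T \times A$ a closed subset.
There are a real number $\eps > 0$, a constant $C_9$ and a finite set $\cB$ of semiabelian subvarieties of $A$ such that:

For every $t \in T$, the set $\{ y \in Y_t \mid \norm{y} \leq \eps \}$ is covered by at most $C_9$ cosets, each of which is contained in $Y_t$ and is a translate of a member of $\cB$.
\end{proposition}

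\begin{proof}
We suppose that $Y \subset T \times B$ for a semiabelian subvariety $B \subset A$, and use induction on $\dim B$.
The points $t$ such that $Y_t = B$ form a closed subset of $T$.
For these one coset is enough, so we remove them.
This already deals with the case $B = 0$.

Choose $m > \dim T$.
Let $Z \subset B^m$ be the Zariski closure of the union of the sets $Y_t^m$.
Then
\[ \dim Z \leq \dim T + m(\dim B - 1) < \dim B^m. \]
Write $\Sigma_t = \{ y \in Y_t \mid \norm{y} \leq \eps \}$.
By Theorem~\ref{remond} for $A^m$ and $\Gamma = 0$, there are cosets $Z_1, \dotsc, Z_R \subset Z$ which cover $\Sigma_t^m$ for all $t$ and all small enough $\eps$.
Each $Z_i$ is a translate of a proper subgroup of $B^m$.
Choose one of the $m$ factors which this subgroup does not contain, and let $E_i \subsetneq B$ be its intersection with that factor.

Suppose that $\Sigma' \subset \Sigma_t$ consists of $n \geq 1$ points, no two of which differ by an element of any $E_i$.
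A point of $Z_i \cap (\Sigma')^m$ is then determined by its coordinates outside the factor chosen for $Z_i$.
Hence $n^m \leq R n^{m-1}$, that is, $n \leq R$.
Taking $\Sigma'$ maximal, we find that $\Sigma_t$ is covered by the sets $b + E_i$ with $b \in \Sigma'$ and $1 \leq i \leq R$.
Each $E_i$ is a finite union of translates of its identity component $E_i^\circ$ by torsion points.
So $\Sigma_t$ is covered by a bounded number of cosets $b + E_i^\circ$ with $\norm{b} \leq \eps$.

A point of $\Sigma_t$ in such a coset has the form $b + y$ with $y \in E_i^\circ$ and $\norm{y} \leq 2\eps$.
After decreasing $\eps$, we conclude by applying the induction hypothesis to the families
\[ \{ ((t,b), y) \in (T \times B) \times E_i^\circ \mid b + y \in Y_t \}. \qedhere \]
\end{proof}

\subsection{Special points in fibres over points of bounded degree}

We call a Shimura variety \defterm{simple} if it is attached to a $\bQ$-simple adjoint group.
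Such a variety has positive dimension, and its generic Mumford--Tate group is the whole group.
We begin with a standard consequence of Goursat's lemma.

\begin{lemma} \label{goursat}
Let $Z$ be a proper special subvariety of a product $Y_1 \times \dotsb \times Y_n$ of simple Shimura varieties.
If $Z$ dominates every factor, then there are $i \neq j$ such that the image of $Z$ in $Y_i \times Y_j$ has dimension $\dim Y_i = \dim Y_j$.
\end{lemma}

\begin{proof}
Let $\gG_i$ be the group of $Y_i$ and $\cD_i^+$ the Hermitian symmetric domain which covers it.
Then $Z$ is the image of $\gH(\bR)^+ x$, where $\gH$ is a proper connected $\bQ$-subgroup of $\prod_i \gG_i$ and $x \in \prod_i \cD_i^+$ factors through $\gH_\bR$.
The image of $Z$ in $Y_i$ contains a dense open set, and so contains a Hodge generic point.
Hence $\gH$ surjects onto each~$\gG_i$.

The radical of $\Lie \gH$ maps to zero in each $\Lie \gG_i$, so $\Lie \gH$ is semisimple.
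For each $i$, one of its simple ideals maps isomorphically to $\Lie \gG_i$ and the others map to zero.
Since $\gH$ is a proper subgroup, the same ideal occurs for two indices $i \neq j$.
As the groups are adjoint, the image of $\gH$ in $\gG_i \times \gG_j$ is the graph of an isomorphism $f$.
We then have $x_j = f \circ x_i$.
So the image of $\gH(\bR)^+ x$ in $\cD_i^+ \times \cD_j^+$ is the graph of an isomorphism $\cD_i^+ \to \cD_j^+$.
\end{proof}

\begin{proposition} \label{product}
Let $S$ be a Shimura variety and $T$ a variety, both defined over $k$.
Let $X \subset S \times T$ be an irreducible closed subvariety and let $d$ be a positive integer.

Suppose that the points $(s,t) \in X$ such that $s$ is special and $[k(t):k] \leq d$ are Zariski dense in $X$.
Then $X = S' \times T'$, where $S' \subset S$ is special and $T' \subset T$ is closed.
\end{proposition}

\begin{proof}
Let $S'$ and $T'$ be the Zariski closures of the projections of $X$.
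By Theorem~\ref{andre-oort}, $S'$ is special.
It remains to prove that $\dim X = \dim S' + \dim T'$.
We are free to replace $k$ by a finite extension.

There is a Shimura variety $\tilde{S}$ with finite surjective morphisms
\[ S' \longleftarrow \tilde{S} \longrightarrow S_1 \times \dotsb \times S_n, \]
where the $S_i$ are simple, such that a point of $\tilde{S}$ is special if and only if either of its images is special (see \cite{EY03} \S2).
Replace $X$ by a component of its preimage in $\tilde{S} \times T'$ which maps onto $X$, and then by the image of this component under the second morphism.
This preserves the hypothesis and the dimensions.
So we may assume that $S = S_1 \times \dotsb \times S_n$ and that $X$ dominates both $S$ and $T$.

Suppose for contradiction that $\dim X < \dim S + \dim T$.
Then $\dim X_t < \dim S$ for all $t$ in a dense open subset $T^\circ \subset T$.
Choose $m > \dim T$.
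As in the proof of Proposition~\ref{uniform-bogomolov}, the union of the sets $X_t^m$, for $t \in T^\circ$, is not Zariski dense in $S^m$.
By Theorem~\ref{andre-oort}, its special points lie in finitely many proper special subvarieties $Z_1, \dotsc, Z_R$ of $S^m$.

Apply Lemma~\ref{goursat} to each $Z_c$, regarding $S^m$ as a product of $mn$ simple factors.
Either $Z_c$ fails to dominate one of the $m$ copies of $S$, or the lemma gives two simple factors which belong to different copies.
In the latter case, the image of $Z_c$ in the product of these two factors is generically finite over each of them.
Hence there are a dense open subset $S^\circ \subset S$ and a constant $C_{10}$ such that each $Z_c$ satisfies one of the following:
\begin{enumerate}[(a)]
\item $Z_c \cap (S^\circ)^m$ is empty;
\item there are indices $l$ and $i$ such that, on $Z_c \cap (S^\circ)^m$, the $S_i$-coordinate in the $l$-th copy of $S$ takes at most $C_{10}$ values once the points in the other $m-1$ copies are fixed.
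\end{enumerate}

Enlarge $k$ so that $X$, $T^\circ$, $S^\circ$ and the $S_i$ are defined over $k$.
By Theorem~\ref{bounded-degree} and the density hypothesis, we can choose $(s,t) \in X \cap (S^\circ \times T^\circ)$ such that $s = (s_1, \dotsc, s_n)$ is special, $[k(t):k] \leq d$ and
\[ [k(s_i):k] > d R C_{10} \quad \text{for every } i. \]

Choose $\sigma_1, \dotsc, \sigma_m \in G_{k(t)}$ independently at random, according to Haar measure.
The point $(\sigma_1 s, \dotsc, \sigma_m s)$ is a special point of $X_t^m \cap (S^\circ)^m$, so it always lies in some $Z_c$ of type (b).
But the probability that it lies in any one such $Z_c$ is at most
\[ \frac{C_{10}}{[k(t, s_i) : k(t)]} \leq \frac{d C_{10}}{[k(s_i):k]} < \frac{1}{R}, \]
where $i$ is the index from (b).
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $A$ act on $S \times A$ by translation in the second factor, and let $B_0$ be the identity component of the stabiliser of $X$.
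Then $X$ is the preimage of an irreducible closed subvariety of $S \times (A/B_0)$ whose stabiliser is finite.
The quotient map multiplies $\norm{\cdot}$ by at most a constant, so this subvariety satisfies the hypothesis of the theorem for the image of $\Gamma$.
The conclusion for this subvariety implies the conclusion for $X$.
We may therefore assume that the stabiliser of $X$ is finite.

Apply Proposition~\ref{uniform-bogomolov} to the family
\[ Y = \{ ((s,a), y) \in X \times A \mid (s, a+y) \in X \}, \]
obtaining $\eps_1$, $C_9$ and $\cB$.
For each non-zero $B \in \cB$, the set
\[ X_B = \{ (s,a) \in X \mid \{ s \} \times (a + B) \subset X \} \]
is closed, because it is an intersection of translates of $X$.
It is not all of $X$, because the stabiliser of $X$ is finite.
Let $X^\circ \subset X$ be the complement of the union of these sets.

Choose a number field $k$ over which $S$, $A$, $X$, $X^\circ$ and the members of a maximal linearly independent subset of $\Gamma$ are defined.
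Let $\eps_2$ and $N$ be given by Theorem~\ref{special-gap} for $S \times S$, $A$, $k$ and $d = C_9^2$.
Put $\eps = \min(\eps_1, \eps_2)/2$, and consider a point
\[ (s,a) \in X^\circ \cap (\CM \times \Gamma_\eps). \]
For $\gamma \in \Gamma$ and $\sigma \in G_k$, the point $\sigma\gamma - \gamma$ is torsion.
Hence
\begin{equation} \label{eqn:differences}
\norm{\sigma a - a} \leq 2\eps \quad \text{for all } \sigma \in G_k.
\end{equation}

First let $\sigma \in G_{k(s)}$.
Then $(s, \sigma a) \in X^\circ$, so $\sigma a - a \in Y_{(s,a)}$.
By \eqref{eqn:differences}, $\sigma a - a$ lies in one of the cosets provided by Proposition~\ref{uniform-bogomolov} for this fibre.
That coset must be a point, since otherwise $(s, \sigma a)$ would lie in some $X_B$.
It follows that
\[ [k(s,a) : k(s)] \leq C_9. \]

Now let $\sigma \in G_k$ be arbitrary.
The point $(s, \sigma s) \in S \times S$ is special, and $\sigma a - a$ has degree at most $C_9^2$ over $k(s, \sigma s)$.
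By \eqref{eqn:differences} and Theorem~\ref{special-gap}, $N(\sigma a - a) = 0$.
Therefore
\[ [k(a) : k] \leq N^{2 \dim A}. \]

The points $(s,a)$ which we have considered are Zariski dense in $X$.
So Proposition~\ref{product} shows that $X = S' \times A'$, where $S'$ is special and $A'$ is an irreducible closed subvariety of $A$.
Finally, the hypothesis of the theorem implies that $A' \cap \Gamma_\delta$ is Zariski dense in $A'$ for every $\delta > 0$.
By Theorem~\ref{remond}, $A'$ is a coset. \qed

\end{document}
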